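\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{lem}[Prop]{Lemma}
\newtheorem{cor}[Prop]{Corollary}
\def\R{\mathbb R}\def\PP{\mathbb P}\def\LL{\mathbb L}\def\Sp{\mathbb S}
\def\cC{\mathcal C}\def\cH{\mathcal H}\def\cG{\mathcal G}\def\cK{\mathcal K}
\def\cN{\mathcal N}\def\cR{\mathcal R}\def\cM{\mathcal M}\def\cO{\mathcal O}
\def\sB{\mathsf B}\def\sfb{\mathsf b}
\def\eps{\varepsilon}\def\pa{\partial}\def\na{\nabla}
\def\tu{\tilde u}\def\tJ{\tilde J}\def\tB{\tilde B}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[The Taylor equations in a ball]{Wellposedness of the nonlinear Taylor equations\\ in a ball with insulating exterior}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Taylor's model of the geodynamo in its original setting, a ball of conducting fluid surrounded by an insulator. We prove that the nonlinear system is locally well-posed for smooth compatible data of any size. The assumptions are a nondegeneracy condition on the magnetic field and the positivity of an explicit quadratic form, the energy of torsional motions. We also exhibit Taylor states at which this form takes negative values, and show that the approximation of the MHD equations by Taylor's model breaks down there.
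\end{abstract}

\maketitle

\section{Presentation of the model and main results}

\subsection{Introduction}
The velocity $u$ and magnetic field $B$ in the Earth's core are commonly described by the dimensionless system
\begin{equation}\label{MHD}
\begin{aligned}
&\eps(\pa_tu+u\cdot\na u)-E\Delta u+e\times u+\na p=\curl B\times B+f,\\
&\pa_tB=\curl(u\times B)+\Delta B,\qquad \Div u=\Div B=0 .
\end{aligned}
\end{equation}
Here $e=e_3$ is the rotation axis and $f$ is the buoyancy force. The Rossby number $\eps$ and the Ekman number $E$ are very small, and in 1963 J.B. Taylor \cite{Taylor} proposed to set both to zero:
\begin{equation}\label{T}
\begin{aligned}
&e\times u+\na p=\curl B\times B+f,\\
&\pa_tB=\curl(u\times B)+\Delta B,\qquad \Div u=\Div B=0 .
\end{aligned}
\end{equation}
He considered a ball with insulating exterior, and argued formally that the field then determines the flow and hence its own evolution. Much geophysical work rests on this argument, see \cite{MP,LIJ,WR,Hardy}. The boundary is a delicate point. Hardy, Livermore, Niesen, Luo and Li \cite{Hardy} showed that Taylor's equation for the flow holds only when $B$ satisfies an additional compatibility condition there, and they described the search for such fields as practically impossible.

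Little is known rigorously. Gallagher and G\'erard-Varet \cite{GGV} observed that the induction term acts as a third order operator, whose second order part may overcome the Laplacian. By a normal form argument, they proved well-posedness in the torus for the linearizations around fields $(B_1(x_3),B_2(x_3),0)$ of non-constant direction. Related results concern the magneto-geostrophic equation \cite{FV}, the dispersion of magneto-Coriolis waves \cite{KY}, and necessary conditions for dynamo action \cite{AG}, where smooth solutions are assumed to exist. We know of no well-posedness theorem for \eqref{T} in a domain with boundary. The purpose of this paper is to prove one in the setting of \cite{Taylor}.

\subsection{The Taylor model in the ball}
Let $\Omega$ be the unit ball, with cylindrical coordinates $(s,\phi,z)$. We write $x=(x',z)$ and
$$h:=\sqrt{1-s^2},\qquad d:=1-|x|^2=h^2-z^2 .$$
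The {\it chord} over $x'$ is the segment $\{x'\}\times[-h,h]$. On the {\it equator} $s=1$ it is a point. The average over the cylinder of radius $s$ in $\overline\Omega$ is denoted by $\langle\cdot\rangle$. Smooth always means smooth up to the boundary.

A divergence-free field $B$ on $\overline\Omega$ is {\it insulated} if it extends continuously to $\R^3$ by a field that is curl-free and divergence-free outside $\overline\Omega$ and vanishes at infinity. We complete \eqref{T} with
\begin{equation}\label{BC}
u\cdot x=0\ \text{ on }\pa\Omega,\qquad B\text{ is insulated},\qquad \int_\Omega u\cdot(e\times x)=0 .
\end{equation}
The last condition fixes the angular momentum, which \eqref{T} leaves free.

The {\it geostrophic} fields are the fields $\zeta=\omega(s)\,e\times x$ in $L^2(\Omega)$. They form a space $\cG$. A force is {\it torque-free} if it is orthogonal to $\cG$. Throughout, $f(t,x)$ is a given smooth torque-free force, for instance $f=0$ or a buoyancy force $\Theta(t,x)x$. The first equation in \eqref{T} then requires $\curl B\times B$ to be torque-free. An insulated field with this property is a {\it Taylor state}.

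As in any parabolic boundary value problem, smoothness up to $t=0$ requires compatibility conditions. We say that $B_0$ is {\it compatible} if \eqref{T}--\eqref{BC} has a solution in formal power series of $t$, with smooth coefficients, such that $B|_{t=0}=B_0$. This is necessary for the existence of a smooth solution. It holds, for every smooth continuation of $f$, whenever $B_0$ is the endpoint of a smooth solution.

\subsection{Admissible fields and statement of the main results}
Let $N$ be the operator on $L^2(\Sp^2)$ that multiplies spherical harmonics of degree $l$ by $1/(l+1)$. For $B$ insulated and $\zeta=\omega(s)\,e\times x\in\cG\cap H^1(\Omega)$, we set
\begin{equation}\label{Q}
Q_B(\zeta):=\int_\Omega s^2B_s^2\,\omega'^2+\int_{\Sp^2}\big(\omega g\,N(\omega g)-\omega^2g\,Ng\big),\qquad g:=\pa_\phi(x\cdot B).
\end{equation}
This is the second variation of the magnetic energy when each cylinder is turned by an angle proportional to $\omega(s)$. It is the potential energy of the torsional oscillations of \cite{Brag,RA}. The second integral comes from the field outside the ball.

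An insulated field $B\in C^3(\overline\Omega)$ is {\it admissible} if the following hold.
\begin{itemize}
\item[(H1)] The functions $B_1(0,0,\cdot)$ and $B_2(0,0,\cdot)$ are linearly independent.
\item[(H2)] There is no chord with $0<s\le1$ on which both $B_s$ and $\pa_\phi B_s$ vanish identically.
\item[(H3)] $Q_B(\zeta)>0$ for all $\zeta\in\cG\cap H^1$ with $\omega$ non-constant.
\end{itemize}
Condition (H1) is the condition of \cite{GGV}, imposed on the axis only. On the equator, (H2) means that $B\cdot x$ has only simple zeros. Thus the magnetic equator may cross the geographic one, as it does on the Earth. Given (H1)--(H2), we shall see that (H3) holds as soon as
\begin{equation}\label{crit}
\langle B_s^2\rangle\ge8(1-s^2)\,\|g\|_{L^\infty(\Sp^2)}^2\quad\text{for all }0<s<1 .
\end{equation}
Admissibility is an open condition and does not depend on the amplitude of $B$. A solution is called admissible if $B(t)$ is admissible for all $t$. Our main result is the following.

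\begin{thm}\label{main}
Let $B_0$ be smooth, admissible and compatible.
\begin{itemize}
\item[(a)] For some $T>0$, system \eqref{T}--\eqref{BC} has an admissible solution $(u,B)\in C^\infty([0,T]\times\overline\Omega)$ with $B(0)=B_0$.
\item[(b)] If $(u',B')$ is any solution on $[0,T]$ with $u'$ and $\curl B'$ bounded, then
$$\sup_{[0,T]}\|B'-B\|_{L^2(\R^3)}^2+\int_0^T\|\curl(B'-B)\|_{L^2}^2\le C\|B'(0)-B_0\|_{L^2(\R^3)}^2 ,$$
where $C$ depends on $(u,B)$ and on these bounds. If $B'(0)=B_0$, then $(u',B')=(u,B)$.
\item[(c)] The solution extends beyond any finite time up to which $(u,\curl B)$ is bounded in $C^{18}_{t,x}$ and $B(t)$ stays in a $C^3$-compact set of admissible fields.
\end{itemize}
\end{thm}

The second result constructs solutions, and hence compatible data, from solutions of the linear induction equation. This weak field regime goes back to \cite{MP}.

\begin{thm}\label{weak}
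Let $(V,B^*)$ be a smooth solution on $[0,T]$ of \eqref{T}--\eqref{BC} with the term $\curl B\times B$ removed. Assume that each $B^*(t)$ is an admissible Taylor state, and let $0<t_0<T$. For small $\lambda>0$, the full system has a smooth admissible solution on $[t_0,T]$ with
$$u=V+O(\lambda),\qquad B=\sqrt\lambda\,\big(B^*+O(\lambda)\big)\qquad\text{in every }C^m .$$
Such pairs $(V,B^*)$ exist for $f=0$ and every $T$.
\end{thm}

Admissible compatible data of arbitrary size exist too: for any $A\ne0$, the pair $(V,AB^*)$ solves \eqref{T} with the torque-free force $f-A^2\curl B^*\times B^*$.

The last result shows that the sign in (H3) is not automatic, and that it matters. We consider \eqref{MHD} with $B$ insulated and the stress-free condition on $u$. A {\it Leray solution} is a weak solution, weakly continuous in $L^2$, that satisfies the energy inequality. Such solutions are produced by the Galerkin method (see \cite{BSW} for a more complete model).

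\begin{thm}\label{unstable}
There are smooth Taylor states $B_0$ satisfying {\rm(H1)--(H2)} for which $Q_{B_0}$ takes negative values. For any such state, there are $\gamma>0$, $c_0\in\R$ and $\xi\in\cG\setminus\{0\}$ with the following property. Let $(u^\eps,B^\eps)$ be Leray solutions of \eqref{MHD} with fixed data $(u_0,B_0)$, and let $\eps\to0$ with $E/\sqrt\eps\to0$. Then for all $\tau\ge0$,
$$\int_\Omega u^\eps(\sqrt\eps\,\tau)\cdot\xi\ \longrightarrow\ c_0+\Big(\int_\Omega u_0\cdot\xi-c_0\Big)\cosh\gamma\tau .$$
In particular, for $u_0$ outside one affine hyperplane, $\sup_{[0,T]}\|u^\eps\|_{L^2}\to\infty$ for every $T>0$.
\end{thm}

So Taylor's constraint alone does not justify the neglect of inertia. We leave two questions open: the initial layer for incompatible data, and the convergence of \eqref{MHD} to \eqref{T} under (H3).

Sections \ref{sec2} to \ref{sec4} contain the proof of Theorem \ref{main}. Section \ref{sec5} contains those of Theorems \ref{weak} and \ref{unstable}.

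\section{Preliminaries and reductions}\label{sec2}

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of $L^2(\Omega)$, and $\|\cdot\|_*$, $(\cdot,\cdot)_*$ for those of $L^2(\R^3)$. Let $\LL$ be the space of $L^2$ divergence-free fields tangent to $\pa\Omega$, $\PP$ the Leray projector onto $\LL$, and $\LL_0$ the orthogonal of $e\times x$ in $\LL$. For a bounded field $W$, the operator
$$\cC_Wv:=\PP(W\times v)$$
is skew-symmetric on $\LL$. The Coriolis operator is $\cC:=\cC_e$. Its kernel is $\cG$, since $\curl\cC v=-\pa_zv$.

\subsection{The Legendre scale}
The Legendre operator $\mathcal L:=-\pa_i(\delta_{ij}-x_ix_j)\pa_j$ equals $n(n+3)$ on the polynomials of degree $n$ that are orthogonal to those of lower degree. We set
$$D:=(\mathcal L+9/4)^{1/2},\qquad \|w\|_m:=\|D^mw\| ,$$
and call $\cH^m$ the corresponding spaces of functions or vector fields. One has
\begin{equation}\label{H1norm}
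\|w\|_1^2=\tfrac94\|w\|^2+\|\sqrt d\,\na w\|^2+\|(x\times\na)w\|^2,
\end{equation}
and $H^m(\Omega)\subset\cH^m$ for $m=1,2$.

The projection $\Sp^4\subset\R^3\times\R^2\to\overline\Omega$ sends the surface measure to a multiple of $dx$, and lifts $\mathcal L$ to $-\Delta_{\Sp^4}$. So $\cH^m$ is the subspace of $H^m(\Sp^4)$ invariant under the rotations of $\R^2$. This has three consequences.
\begin{itemize}
\item The Leibniz rule and the four-dimensional Sobolev embeddings hold in the scale $\cH^m$.
\item For polynomials of degree $n$, $\|p\|_\infty\le Cn^2\|p\|$. Together with Markov's inequality $\|\na p\|_\infty\le Cn^2\|p\|_\infty$, this gives $\cH^m\subset C^l(\overline\Omega)$ for $m>2l+2$.
\item For $\varphi\in C^3(\overline\Omega)$, the commutator $[D,\varphi]$ is bounded on $\cH^0,\cH^1,\cH^2$ by $C\|\varphi\|_{C^3}$. Indeed, by Calder\'on's theorem \cite[\S3.6]{MT}, the commutator of a classical first order pseudodifferential operator with a Lipschitz function is bounded on $L^2$. One then differentiates along the rotations of $\Sp^4$, which commute with $D$.
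\end{itemize}

The Neumann problem in $\Omega$ with polynomial data has a polynomial solution, so that $\PP$ preserves the polynomial fields of degree at most $n$. Since $\PP$ is self-adjoint,
\begin{equation}\label{commute}
[D,\PP]=[D,\cC]=0 .
\end{equation}
The preservation of the degree is classical \cite{BR}, and \eqref{commute} is due to Colin de Verdi\`ere and Vidal \cite{CV}. Note that $D$ also preserves $\LL_0$.

For divergence-free $w$, we have $\pa_i(x\cdot w)=w_i+(x_j\pa_i-x_i\pa_j)w_j$. Hence
\begin{equation}\label{basic}
\|\sqrt d\,\na w\|+\|x\cdot\curl w\|+\|\na(x\cdot w)\|\le C\|w\|_1,\qquad w\in\LL\cap H^1 .
\end{equation}
We shall also use the identity
\begin{equation}\label{split}
|x|^2\,W\cdot\na=(x\cdot W)\,x\cdot\na+(x\times W)\cdot(x\times\na).
\end{equation}

\subsection{Formulation in terms of the current}
Let $K_0w$ be the Newtonian potential of $1_\Omega w$. For $j\in\LL$ we set
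$$\sB j:=\curl K_0j,\qquad Kj:=\PP(K_0j|_\Omega).$$
The insulated fields are the fields $B=\sB J$ with $J=\curl B\in\LL$. For $a\in\LL\cap H^1$, let $\sfb(a)$ be the extension of $\curl a$ by the decaying potential field with the same normal component. Then
\begin{equation}\label{ab}
\|\sfb(a)\|_*\approx\|a\|_{H^1},\qquad \sfb(Kj)=\sB j,\qquad (\sB j,\sfb(a))_*=(j,a).
\end{equation}
The first relation is the div-curl estimate. For the last one, write $\sfb(a)=\curl A$ on $\R^3$ and note that $\PP A=a$.

\begin{lem}
For $m\ge0$, $K$ is bounded from $\LL\cap\cH^m$ to $\cH^{m+2}$, and $\sB$ from $\LL\cap\cH^m$ to $\cH^{m+1}$.
\end{lem}
\begin{proof}
If $Y$ is a homogeneous harmonic polynomial, then $K_0(|x|^{2k}Y)=(c_1|x|^{2k+2}+c_2)Y$ in $\Omega$. So $K_0$ and $\pa_iK_0$ raise the degree by at most two. They are symmetric and skew-symmetric respectively, so they only couple eigenspaces of $D$ whose indices differ by at most two. The general case thus follows from the case $m=0$, which is elliptic regularity.
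\end{proof}

The next lemma is Taylor's construction \cite{Taylor}, with attention to smoothness.

\begin{lem}\label{range}
If $F$ is smooth and torque-free, there is a smooth $V\in\LL_0$, depending linearly and continuously on $F$, such that $\cC V=\PP F$.
\end{lem}
\begin{proof}
Let $p=\int_0^zF_3$. Let $V^0$ be the divergence-free field with horizontal part $-e\times(F-\na p)$ and with $V^0_3=0$ at $z=0$. Then $e\times V^0+\na p=F$. By Whitney's theorem on even functions \cite{Wh}, $x\cdot V^0=G_0(x')+zG_1(x')$ on $\Sp^2$, with $G_0,G_1$ smooth on the closed disc. As $F$ is torque-free, $V^0$ has no flux through any cylinder, hence none through the union of its two caps. So $G_0$ has zero mean on circles, and $p_0:=\frac1{2\pi}\int_0^{2\pi}\alpha\,G_0(s,\phi+\alpha)\,d\alpha$ is a smooth solution of $\pa_\phi p_0=G_0$. We take $V=V^0+e\times\na p_0-G_1e$ and subtract a multiple of $e\times x$.
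\end{proof}

From now on, $V(t)\in\LL_0$ is smooth and $\cC V=\PP f$. A curl-free element of $\LL$ is zero. So, after replacing $B$ by $\sqrt\lambda B$, system \eqref{T}--\eqref{BC} is equivalent to
\begin{equation}\label{S}
\lambda^{-1}\cC(u-V)+\cC_BJ=0,\qquad K\pa_tJ+J+\cC_Bu=0,\qquad B=\sB J ,
\end{equation}
with $u\in\LL_0$ and $J\in\LL$. Theorem \ref{main} only needs $\lambda=1$, but our estimates are uniform in $\lambda\in(0,1]$. The Lorentz force is the divergence on $\R^3$ of a symmetric tensor of size $O(|x|^{-6})$, so that
\begin{equation}\label{torque}
(\cC_{\sB J}J,\,e\times x)=0\qquad\text{for all bounded }J\in\LL .
\end{equation}

For smooth $v,w\in\LL$, let $\{v,w\}:=\curl(v\times w)=w\cdot\na v-v\cdot\na w\in\LL$. Since $v\times w$ is normal to the boundary,
\begin{equation}\label{ibp}
(A,\{v,w\})=(\curl A,v\times w)\qquad\text{for all }A\in H^1(\Omega).
\end{equation}
If $W=\curl A$, then $(\cC_Wv,w)=(A,\{v,w\})$, and the Jacobi identity gives
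\begin{equation}\label{jacobi}
(\cC_Wv_1,\{v_2,v_3\})+(\cC_Wv_2,\{v_3,v_1\})+(\cC_Wv_3,\{v_1,v_2\})=0 .
\end{equation}
For $w\in\LL\cap C^1(\overline\Omega)$ we have $|x\cdot w|\le Cd$. By \eqref{H1norm} and \eqref{split}, the map $\{\cdot,w\}$ and its adjoint are then bounded from $\cH^1$ to $L^2$ and from $L^2$ to $\cH^{-1}$.

\subsection{The torsional energy}
Given $B=\sB J\in C^3(\overline\Omega)$, we write $b[\zeta]:=\sfb(\PP(\zeta\times B))$.

\begin{lem}\label{lemQ}
The symmetric bilinear form associated with \eqref{Q} is
\begin{equation}\label{Q2}
Q_B(\zeta,\xi)=(b[\zeta],b[\xi])_*-(J\times b[\zeta],\xi).
\end{equation}
Under {\rm(H1)--(H2)}, every $\zeta\in\cG$ with $\curl(\zeta\times B)\in L^2$ belongs to $H^1$, and
\begin{equation}\label{garding}
\|\zeta\|_{H^1}\le C(\|b[\zeta]\|_*+\|\zeta\|).
\end{equation}
In that case \eqref{crit} implies {\rm(H3)}. Finally, admissibility is open for the $C^1$ topology.
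\end{lem}
\begin{proof}
We apply Hardy's inequality in the variable $h$ on $[0,\frac12]$ and $[\frac12,1]$, and use $h^2s^4\ge\frac9{16}\min(h,1-h)^2$. With $c=\omega|_{h=1/2}$, this gives
\begin{equation}\label{hardy}
\int_{\Sp^2}(\omega-c)^2=4\pi\int_0^1(\omega-c)^2dh\le\frac{64}9\,4\pi\int_0^1h^2s^4(\pa_h\omega)^2dh=\frac{64}9\int_\Omega h^2s^2\omega'^2 .
\end{equation}
So both sides of \eqref{Q2} are continuous on $\cG\cap H^1$. By dilation and mollification, we may assume that $\zeta$ and $\xi$ are smooth.

Transport $B$ in $\Omega$ by the commuting flows of $\zeta$ and $\xi$, for times $\alpha$ and $\alpha'$, and extend the result by a potential field. By \eqref{ab}, the derivative $\pa_\alpha\pa_{\alpha'}$ of the energy $\frac12\|\cdot\|_*^2$ at zero is $(b[\zeta],b[\xi])_*+(J,\xi\times b[\zeta])$. This is the right-hand side of \eqref{Q2}, which is therefore symmetric. On the other hand, for $\alpha'=0$ the energy equals
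$$\frac12\int_\Omega|B+\alpha sB_s\omega'e_\phi|^2+\frac12\int_{\Sp^2}B^\alpha_n\,NB_n^\alpha,\qquad B_n^\alpha:=(x\cdot B)(s,\phi-\alpha\omega,z).$$
Its second derivative at $\alpha=0$ is \eqref{Q}. This proves \eqref{Q2}.

The $s$ and $\phi$ components of $\curl(\zeta\times B)$ are $-\omega\pa_\phi B_s$ and $sB_s\omega'-\omega\pa_\phi B_\phi$. By (H1), $\langle(\pa_\phi B_s)^2\rangle$ is bounded below near the axis, which controls $\|\omega\|$. By (H1)--(H2), $\langle B_s^2\rangle$ is bounded below on $(0,1]$, which then controls $\|s\omega'\|$. This gives \eqref{garding}.

Next, $Q_B$ is unchanged when a constant is added to $\omega$. Also $N\ge0$, and $\|Ng\|_\infty\le\|g\|_\infty$ because $Ng$ is the average along radii of the harmonic extension of $g$. So \eqref{crit} and \eqref{hardy} give $Q_B(\zeta)\ge\frac19\int_\Omega s^2B_s^2\omega'^2$.

By \eqref{Q2}, \eqref{garding} and Rellich's theorem, (H3) makes $Q_B$ coercive on $\cG\cap H^1\cap\LL_0$. This property is open. Condition (H1) is open and implies, uniformly for nearby fields, that $B_s\not\equiv0$ on the chords close to the axis. On the other chords, (H2) is open by compactness.
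\end{proof}

\subsection{General strategy}
Let $(v,j)$ solve the linearization of \eqref{S}, and let $b=\sB j$. The energy identity controls $j$ in $L^2$, but it contains the term $(J\times b,v)$, and the velocity has no energy of its own. The equations only provide $\cC v$ and $\cC_Bv$. In Section \ref{sec3} we show that these two quantities together control $v$ with a loss of one derivative in the Legendre scale, and with an arbitrarily small constant. The main difficulty lies at the points of the equator where $B\cdot x=0$, since both $e$ and $B$ are tangent to the boundary there.

This is not enough at high time frequencies, because $\cC_Bv$ contains $K\pa_tj$. In Section \ref{sec4} we therefore write $v=\pa_t\zeta+D^2\zeta$. The field $\zeta$ plays the role of the Lagrangian displacement in the energy principles of ideal MHD \cite{BFKK,FR}. By \eqref{jacobi}, the bad term is a time derivative up to small errors, and (H3) makes the corrected energy positive. Higher regularity is obtained by differentiating in time first.

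\section{Compactness argument}\label{sec3}

\begin{Prop}\label{compact}
Let $B_n\to B_\infty$ in $C^3(\overline\Omega)$ be divergence-free, with $B_\infty$ satisfying {\rm(H1)--(H2)}. Let $m\in\{0,1\}$ and $v_n,\theta_n\in\LL$. Assume that $v_n$ is bounded in $\cH^m$, that $\theta_n$ and $\cC_{B_n}v_n$ are bounded in $\cH^{m+1}$, and that $r_n:=\cC v_n-\cC_{B_n}\theta_n$ is precompact in $\cH^{m+1}$. Then $v_n$ is precompact in $\cH^m$.
\end{Prop}

\begin{cor}\label{cor}
Let $\cK$ be a $C^3$-compact set of admissible fields and $\eta>0$. There is $C_\eta$ such that for $B\in\cK$, $v\in\LL_0\cap\cH^2$ and $\theta\in\LL\cap\cH^2$,
$$\|v\|_1\le\eta\big(\|\theta\|_2+\|\cC_Bv\|_2\big)+C_\eta\big(\|\cC v-\cC_B\theta\|_2+\|\theta\|+\|\cC_Bv\|\big).$$
\end{cor}
\begin{proof}
Otherwise the proposition yields $B\in\cK$ and $v\in\LL_0$ with $\|v\|_1=1$ and $\cC v=\cC_Bv=0$. By Lemma \ref{lemQ}, $v\in\cG\cap H^1$ and $Q_B(v)=0$, which contradicts (H3).
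\end{proof}

The rest of this section proves the proposition.

\subsection{Reduction to weakly null sequences}
The case $m=1$ follows from the case $m=0$ applied to $(Dv_n,D\theta_n)$, by \eqref{commute} and the bounds on $[D,\cC_{B_n}]$. So let $m=0$, and set $S_k:=D(D+k)^{-1}$. The commutator
$$[S_k,\cC_{B_n}]=k(D+k)^{-1}[D,\cC_{B_n}](D+k)^{-1}$$
has norm $O(1)$ from $L^2$ to $\cH^1$, and $O(1/k)$ on $\cH^1$. If $v_n$ is not precompact, then $\|S_{k_n}v_n\|\ge c>0$ along a subsequence, for some $k_n\to\infty$. We apply $S_{k_n}(1-S_{l_n})^{10}$ to $v_n$ and $\theta_n$, with $l_n$ very large. It is then enough to prove that $v_n\to0$ in $L^2$ when, in addition,
$$v_n,\theta_n\in C^3(\overline\Omega),\qquad v_n\rightharpoonup0\text{ in }L^2,\qquad\theta_n\to0\text{ in }L^2,\qquad r_n\to0\text{ in }\cH^1 .$$

We drop the index $n$. Applied to functions, $O(1)$ and $o(1)$ refer to the $L^2(\Omega)$ norm. Let
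$$X:=B\cdot\na,\qquad\beta:=sB_s,\qquad q:=x\cdot v,\qquad\sigma:=x\cdot\theta ,$$
and let $\beta_\infty$ be the limit of $\beta$. Applying \eqref{basic} to $r$, $\theta$ and $\cC_Bv$, we get
\begin{align}
&\sqrt d\,\pa_zv=\sqrt d\,X\theta+o(1)=O(1),&&\sqrt d\,Xv=O(1),\label{e1}\\
&\pa_zq=v_3+X\sigma+o(1)=O(1),&&Xq=O(1),\qquad\na\sigma=O(1).\label{e2}
\end{align}
The functions $\sigma$ and $q$ vanish on $\pa\Omega$, and $\sigma=o(1)$. Hardy's inequality, in $\Omega$ and on each chord, gives
\begin{equation}\label{e3}
\sigma/d=O(1),\qquad\sigma/\sqrt d=o(1),\qquad hq/d=O(1).
\end{equation}
Since $d\le h^2$, we deduce that $q/h$ and $sv_s/h=(q-zv_3)/h$ are $O(1)$.

Let $\bar w$ denote the average of $w$ over each chord. The Poincar\'e and Sobolev inequalities for zonal functions on $\Sp^2$ read
\begin{equation}\label{chord}
\begin{aligned}
\int_{-h}^h|w-\bar w|^2dz&\le\frac12\int_{-h}^hd\,|\pa_zw|^2dz,\\
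\int_{(1-\eta)h<|z|<h}|w|^2dz&\le C\sqrt\eta\int_{-h}^h\big(|w|^2+d\,|\pa_zw|^2\big)dz .
\end{aligned}
\end{equation}

\subsection{Two multiplier estimates}
For $M\ge1$, let $\kappa_M:=(\beta^2+M^2h^2)^{1/2}$. We have $Xh^2=-2\beta$ and $Xd=-2\beta-2zB_3$, so that pointwise
$$\Big|X\Big(\frac{d\,\beta}{\kappa_M^2}\Big)+\frac{2\beta^2(\beta^2+M^2z^2)}{\kappa_M^4}\Big|\le\frac CM,\qquad\frac{\sqrt d\,|\beta|}{\kappa_M^2}\le\frac1M .$$
The integral of $X(d\,\beta\kappa_M^{-2}|v|^2)$ over $\Omega$ is zero. With \eqref{e1}, this gives the first estimate:
\begin{equation}\label{m1}
\int_{\{|\beta|\ge Mh\}}|v|^2\le C/M .
\end{equation}

For the second one, let $\chi\in C_c^\infty(-1,1)$ and let $\psi(x')$ be smooth and supported in $\{s\ge s_0\}$, $s_0>0$. Both take values in $[0,1]$. Let $\cO$ be the support of $\chi(z/h)\psi$. We claim that
\begin{equation}\label{m2}
\Big|\int\chi\Big(\frac zh\Big)\psi^2\frac{h^3}{\kappa_1^3}\,\pa_\phi\beta\,\frac{v_\phi^2}{s^2}\Big|\le C\Big\|1_\cO\,\psi\Big(\frac{|v_s|}h+|v_3|\Big)\Big\|+C_\psi\int_\cO\big(|\beta||v|^2+v_s^2\big),
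\end{equation}
where $C$ depends on $\chi$ and $s_0$ but not on $\psi$.

To see this we use the coordinates $(s^2/2,\phi,z)$, which have Jacobian one. In them, $X=\beta\pa_1+\beta_2\pa_2+\beta_3\pa_3$, and $w:=(sv_s,v_\phi/s,v_3)$ satisfies $\pa_iw_i=0$. Let $\gamma:=\chi(z/h)\psi^2h/\kappa_1$. Integrating by parts and using $\pa_iw_i=0$ twice, we find
\begin{align*}
\int\gamma w_1Xw_2={}&-\frac12\int\pa_2(\gamma\beta)w_2^2-\int\pa_1(\gamma\beta)w_1w_2-\int w_3\,\pa_3(\gamma\beta w_2)\\
&+\frac12\int\pa_1(\gamma\beta_2)w_1^2+\int\gamma w_1(\beta_3\pa_3w_2-\beta_2\pa_3w_3).
\end{align*}
The equator contributes nothing, because the chords shrink to points and $\gamma,w$ are bounded. The terms in which $\psi$ is differentiated are bounded by the last term of \eqref{m2}. In the others, the coefficients $\gamma\beta$, $\pa_3(\gamma\beta)$, $\pa_1(\gamma\beta)$, $\pa_1(\gamma\beta_2)$ are bounded by $C\psi^2$ times $h$, $1$, $h^{-1}$, $h^{-2}$ respectively. On $\cO$ we have $h\le C\sqrt d$, so that $h\pa_3w$, $hXw_2$ and $w_1/h$ are $O(1)$ there. Since $\pa_2(h\beta/\kappa_1)=(h/\kappa_1)^3\pa_\phi\beta$, estimate \eqref{m2} follows.

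\subsection{The interior}
After extraction, $v_n$ has a microlocal defect measure \cite{Ge,Ta}. This is a nonnegative Hermitian matrix of measures $\mu$ on $\Omega\times\Sp^2$, such that $(Av_j,v_i)\to\int a\,d\mu_{ji}$ for every classical operator $A$ of order zero with principal symbol $a$ and compactly supported kernel. As $\Div v=0$, and $\pa_zv$, $Xv$ are bounded in $L^2_{loc}$, the localization principle of \cite{Ge,Ta} gives
$$\mu\,\xi=0,\qquad\xi_3\,\mu=0,\qquad(B_\infty\cdot\xi)\,\mu=0 .$$
By \eqref{e1}, Calder\'on's theorem and $\theta=o(1)$,
$$(\pa_zv_i,Av_j)=-(\theta_i,AXv_j+[X,A]v_j)+o(1)\to0 .$$
The same holds for $A^*$, so $([\pa_z,A]v_j,v_i)\to0$. This means that $\pa_z\mu=0$. We can thus write $\mu=\Pi(x',\xi)\,d\mu_0(x',\xi)\,dz$, with $\Pi\ge0$ of trace one.

By \eqref{e3}, $\int(h/d)^2\,x\cdot\Pi x\,d\mu_0\,dz<\infty$. For $\mu_0$-almost every $(x',\xi)$, it follows that $\Pi x=0$ at both ends $z=\pm h$ of the chord. So $\Pi$ annihilates $e$, $(x',0)$ and the horizontal vector $\xi$. Moreover $B_\infty\cdot\xi$ vanishes on the whole chord. By (H1), $x'\ne0$. Since $\Pi\ne0$, we must have $\xi=\pm e_s$. We conclude that $v_s,v_3\to0$ in $L^2_{loc}(\Omega)$, and that $\mu$ is carried by chords with $0<s<1$ on which $\beta_\infty\equiv0$.

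By (H2), such a chord has an interior point where $\pa_\phi\beta_\infty\ne0$. We apply \eqref{m2} with $\cO$ a small neighbourhood of this point. The right-hand side tends to zero, so $\mu$ vanishes near the point, and hence near the chord. Therefore $\mu=0$ and $v\to0$ in $L^2_{loc}(\Omega)$. By \eqref{e1} and \eqref{chord}, $v\to0$ in $L^2(\{h\ge h_0\})$ for every $h_0>0$.

\subsection{The equator}
By (H2), the set $\mathcal Z$ of zeros of $\beta_\infty$ on the equator is finite. The previous step and \eqref{m1} show that $v\to0$ in $L^2$ outside any neighbourhood of $\mathcal Z$. At the points of $\mathcal Z$, both $d$ and $x\cdot B_\infty$ vanish. By \eqref{split}, the norm of $\sqrt d\,X\theta$ on a small neighbourhood of $\mathcal Z$ is therefore as small as we wish, for large $n$. With \eqref{e1} and \eqref{chord}, this gives $v-\bar v=o(1)$.

Averaging \eqref{e2} over chords, we get $\bar v_3=-\overline{X\sigma}+o(1)$. Hence
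$$\|\bar v_3\|^2=-(X\sigma,v_3)+o(1)=(\sigma/\sqrt d,\sqrt d\,Xv_3)+o(1)\to0 .$$
So $v_3=o(1)$.

Fix a point of $\mathcal Z$, and let $\psi(x')$ be equal to one near it, with small support. Integrating by parts in $z$ and then using \eqref{e2},
$$\|\psi q/h\|^2=-2(\psi^2zq/h^2,\pa_zq)=2\big(X(\psi^2zq/h^2),\sigma\big)+o(1).$$
Moreover
$$|X(\psi^2zq/h^2)|\le C_\psi\big(|Xq|+|q|/h\big)/h+2\psi^2|\beta||q|/h^3 .$$
By \eqref{e3}, $\sigma/h=o(1)$ and $\sigma/h^2=O(1)$. We obtain
$$\limsup\|\psi v_s/h\|^2\le C\sup_{\operatorname{supp}\psi}|\beta_\infty| .$$

We now use \eqref{m2}. Its last term tends to zero, and $|\pa_\phi\beta|\ge c>0$ on the support of $\psi$, with a constant sign. For fixed $\chi$ and $M$ we get
$$\limsup\int_{\{|\beta|\le Mh\}}\chi(z/h)\,\psi^2|v|^2\le C_{\chi,M}\sup_{\operatorname{supp}\psi}|\beta_\infty|^{1/2}.$$
The left-hand side does not change when the support of $\psi$ shrinks, so it is zero. The regions $\{|\beta|\ge Mh\}$ and $\{\chi\neq1\}$ carry an arbitrarily small mass, by \eqref{m1} and \eqref{chord}. Hence $v\to0$ in $L^2(\Omega)$, and Proposition \ref{compact} is proved.

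\section{Normal form argument}\label{sec4}

In this section, $\cK$ is a $C^3$-compact set of admissible fields, and $|y|_m$ is the norm of $y$ in $L^2_t\cH^m$ on the time interval at hand. To construct solutions we add a friction of strength $\nu\ge0$.

\subsection{The linearized system}
We consider a background $B=\sB J$ on $[0,T]$ such that $B(t)\in\cK$ and
\begin{equation}\label{back}
\PP(J\times B)=\lambda^{-1}\cC U+\nu U',\qquad\|(J,U,U')\|_{W^{1,\infty}(0,T;\LL\cap\cH^{10})}\le M .
\end{equation}
With $a=Kj$ and $b=\sB j$, the system is
\begin{equation}\label{lin}
\begin{aligned}
&(\nu+\lambda^{-1}\cC)v+\cC_Bj=\PP(J\times b)+F,\\
&\pa_ta+j+\cC_Bv=G .
\end{aligned}
\end{equation}
Let $P:=\pa_t+D^2$, and define $\zeta$ by $P\zeta=v$, $\zeta(0)=0$.

\begin{Prop}\label{linear}
There are $\tau,\nu_0,C>0$, depending only on $\cK$ and $M$, with the following property. If $T\le\tau$, $0\le\nu\le\nu_0$, and if $v\in L^2(0,T;\LL_0)$ and $j,F,G\in L^2(0,T;\LL)$ satisfy \eqref{lin}, then
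\begin{multline*}
\sup_t\big(\|b\|_*^2+\|\zeta\|^2\big)+|j|_0^2+\nu|v|_0^2+|\zeta|_1^2\\
\le C\Big(\|b(0)\|_*^2+|F|_0^2+|G|_0^2+\sup_t\Big|\int_0^t(F,v)\Big|\Big).
\end{multline*}
\end{Prop}

\begin{proof}
Since $j$ and $K\pa_tj$ are in $L^2_t\LL$, the field $b$ is continuous in $L^2(\R^3)$. Testing \eqref{lin} with $(v,j)$ gives
\begin{equation}\label{energy}
\frac12\frac d{dt}\|b\|_*^2+\|j\|^2+\nu\|v\|^2=(J\times b,v)+(F,v)+(G,j).
\end{equation}
Suppose that the proposition is false. There is then a sequence, whose index we omit, along which $T\to0$, $\nu\to0$, the left-hand side equals one and the bracket on the right tends to zero. We may assume that $B(t)\to B_\infty\in\cK$ in $C^3$, uniformly in $t$.

\smallskip
{\it Step 1. Bounds on $\zeta$.} Set $[y]:=\sup_t\|y\|_1+|y|_2+|\pa_ty|_0$. The energy estimate for $P$ reads $[y]\le C(\|y(0)\|_1+|Py|_0)$. Call a sequence $y$ {\it weak} if $[y]=O(1)$ and $\|y(0)\|\to0$. Since $T\to0$, a weak sequence satisfies $\sup_t\|y\|+|y|_1\to0$.

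Define $\theta$ by $P\theta=-j$, $\theta(0)=0$, and set
$$r:=\lambda^{-1}\cC\zeta-\cC_B\theta,\qquad\rho:=a+\cC_B\zeta .$$
By \eqref{commute} and \eqref{lin},
\begin{align*}
Pr&=\PP(J\times b)+F-\nu v-[P,\cC_B]\theta,\\
P\rho&=G-j+D^2Kj+[P,\cC_B]\zeta .
\end{align*}
The commutator $[P,\cC_B]$ is bounded from $\cH^1$ to $L^2$. So $\theta$ is weak, $[r]\to0$, and $\lambda^{-1}\cC\zeta$ and $\rho$ are weak. Moreover $|a|_2$ and $\sup_t\|a\|_{H^1}$ are bounded, and $|a|_0\to0$.

We have $\cC\zeta=\cC_B(\lambda\theta)+\lambda r$ and $\cC_B\zeta=\rho-a$. Corollary \ref{cor}, and Proposition \ref{compact} with $m=0$, give
\begin{equation}\label{zeta}
|\zeta|_1\to0,\qquad\zeta(t)\text{ is precompact in }L^2\text{ along any sequence of times }t .
\end{equation}

{\it Step 2. The bad term.} We write $A\simeq A'$ if $\sup_t|\int_0^t(A-A')|\to0$, and use a dot for $\pa_t$. Let $y$ be weak and $W\in\{J,U\}$. Along any sequence of times, the image of $y(t)$ by the adjoint of $\{\cdot,W\}$ tends weakly to zero in $L^2$. By \eqref{zeta}, $(\{\zeta,W\},y)\to0$ uniformly in $t$. Using $|\zeta|_1\to0$ and integrating by parts in time, we obtain
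\begin{equation}\label{negl}
(\{\zeta,W\},\dot y)\simeq0,\qquad\frac d{dt}(\{\zeta,W\},y)\simeq0,\qquad(\{\dot\zeta,W\},y)\simeq0 .
\end{equation}

We have $|(J\times b,D^2\zeta)|\le C\|j\|\|\zeta\|_1$. The current $J$ is tangent to the boundary, so \eqref{ibp} applies and gives
$$(J\times b,v)\simeq(J\times b,\dot\zeta)=(\{\dot\zeta,J\},a)\simeq-(\{\dot\zeta,J\},\cC_B\zeta).$$
We now apply \eqref{jacobi} with $W=B$ to the triple $(\zeta,\dot\zeta,J)$. By density it holds for $\zeta\in\cH^1$ and $\dot\zeta\in L^2$, if the term with $\{\zeta,\dot\zeta\}$ is read through \eqref{ibp}. We get
$$\frac d{dt}(\{\zeta,J\},\cC_B\zeta)\simeq2(\{\dot\zeta,J\},\cC_B\zeta)+(\cC_BJ,\{\zeta,\dot\zeta\}).$$
For the last term we use \eqref{back}, and \eqref{jacobi} with $W=e$. With $y=\lambda^{-1}\cC\zeta$,
$$(\cC_BJ,\{\zeta,\dot\zeta\})=(y,\{\dot\zeta,U\})-(\dot y,\{\zeta,U\})-\nu(\curl U',\zeta\times\dot\zeta)\simeq0 ,$$
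by \eqref{negl} and $\sqrt\nu\,|\dot\zeta|_0=O(1)$. Altogether,
$$(J\times b,v)\simeq-\frac12\frac d{dt}(\{\zeta,J\},\rho-a)\simeq\frac12\frac d{dt}(J\times b,\zeta).$$
So \eqref{energy} yields, uniformly in $t$,
\begin{equation}\label{corrected}
\|b(t)\|_*^2-(J\times b,\zeta)(t)+2\int_0^t\big(\|j\|^2+\nu\|v\|^2\big)\to0 .
\end{equation}

{\it Step 3. Positivity.} Take any sequence of times $t$. After extraction, $\zeta(t)\to\zeta_\infty$ in $L^2$. Since $\cC\zeta$ and $\rho$ are weak, $\zeta_\infty\in\cG\cap\LL_0$ and $a(t)\rightharpoonup\PP(\zeta_\infty\times B_\infty)$ in $H^1$. By Lemma \ref{lemQ}, $\zeta_\infty\in H^1$ and $b(t)\rightharpoonup b[\zeta_\infty]$. Now \eqref{corrected} gives $Q_{B_\infty}(\zeta_\infty)\le0$, so $\zeta_\infty=0$ by (H3).

Thus $\sup_t\|\zeta\|\to0$. By \eqref{zeta} and \eqref{corrected}, the whole left-hand side in the proposition tends to zero, which is a contradiction.
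\end{proof}

\subsection{Higher order estimates}
Let $(u^a,J^a)$ be smooth on $[0,T]$ with values in $\LL_0\times\LL$, let $B^a=\sB J^a$, and set
$$R_1:=-\lambda^{-1}\cC(u^a-V)-\cC_{B^a}J^a .$$
Let $R_2$ be smooth with values in $\LL$. We assume that $R_1$ and $R_2$ vanish to infinite order at $t=0$. We look for $u=u^a+\tu$, $J=J^a+\tJ$, $B=\sB J=B^a+\tB$ such that
\begin{equation}\label{damped}
\begin{aligned}
&(\nu+\lambda^{-1}\cC)\tu+\cC_B\tJ=\PP(J^a\times\tB)+R_1,\\
&K\pa_t\tJ+\tJ+\cC_B\tu=\PP(u^a\times\tB)+R_2 .
\end{aligned}
\end{equation}
The first equation is the relation in \eqref{back}, with $U=u-V$ and $U'=\tu$. For $\nu=0$, system \eqref{damped} coincides with \eqref{S} at the times when
\begin{equation}\label{R2}
R_2=-K\pa_tJ^a-J^a-\cC_{B^a}u^a .
\end{equation}
We require $\tu\in\LL_0$. For $\nu>0$ this is automatic, by \eqref{torque}.

The {\it weight} of the norm $|\pa_t^ly|_m$ is $2l+m$. Let $Y^k(t)$ be the space of functions on $(0,t)$ whose extension by zero to negative times has finite norms up to weight $2k$. We set $\cR_k:=\|(R_1,R_2)\|_{Y^{k+1}(T)}$ and, with norms taken on $(0,t)$,
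\begin{multline*}
\cN_k(t):=\sum_{l\le k}|\pa_t^l(\tJ,\sqrt\nu\,\tu)|_{2(k-l)}+\sum_{l<k}|\pa_t^l\tu|_{2(k-l)-1}\\
+\sup_{(0,t)}\big(\|\pa_t^k\tB\|_*+\|\pa_t^{k-1}\tu\|\big).
\end{multline*}
So $\cN_k$ controls $\tu$, $\tJ$, $\tB$ up to the weights $2k-1$, $2k$, $2k+1$. Integration in time gives
\begin{equation}\label{poincare}
\cN_{k-1}(t)\le C\|\cN_k\|_{L^2(0,t)} .
\end{equation}

\begin{Prop}\label{high}
Let $k\ge10$ and $M>0$. There are $\nu_k,C_k>0$ such that any solution $(\tu,\tJ)\in Y^k(t)$ of \eqref{damped} with $0\le\nu\le\nu_k$, $B([0,t])\subset\cK$ and $\cN_{k-1}(t)\le M$ satisfies $\cN_k(t)\le C_k\cR_k$. The constants depend only on $k,M,\cK$ and on upper bounds for $T$ and for the derivatives of $u^a,J^a,V$.
\end{Prop}

\begin{proof}
Call a quantity {\it negligible} if, for each $\eta>0$ and for $\nu$ small depending on $\eta$, it is at most
$$\eta\,\cN_k(t)+C_\eta\big(\cR_k+\|\cN_k\|_{L^2(0,t)}\big).$$
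By Gronwall's lemma, it suffices to show that $\cN_k$ is negligible. By \eqref{poincare}, interpolation, and the supremum in $\cN_k$, the norms of $\tu$, $\tJ$, $\tB$ up to the weights $2k-2$, $2k-1$, $2k$ are negligible.

Below, we differentiate products by the Leibniz rule on $\Sp^4$, up to a total weight $2k+1$. One of the two factors then has weight at most $k$. It is bounded in $L^\infty_{t,x}$ in terms of $M$, because $k+5\le2k-3$. So each term is bounded by the $L^2$ norm of a single derivative of $\tu$, $\tJ$ or $\tB$.

\smallskip
{\it Step 1. The velocity.} Let $l<k$ and $\Gamma=D^{2(k-1-l)}\pa_t^l$. We apply Corollary \ref{cor} to $v=\Gamma\tu$ and $\theta=-\lambda\Gamma\tJ$. By \eqref{damped},
\begin{align*}
\cC v-\cC_B\theta&=\lambda\Gamma\big(\PP(J^a\times\tB)+R_1-\nu\tu\big)-\lambda[\Gamma,\cC_B]\tJ,\\
\cC_Bv&=\Gamma\big(\PP(u^a\times\tB)+R_2-\tJ-K\pa_t\tJ\big)-[\Gamma,\cC_B]\tu .
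\end{align*}
The first line is negligible in the norm $|\cdot|_2$, the friction term being at most $\sqrt\nu\,\cN_k$. Also $|\theta|_2+|\cC_Bv|_2\le C(\cN_k+\cR_k)$, while $|\theta|_0$ and $|v|_0$ are negligible. So $\tu$ is negligible up to weight $2k-1$.

\smallskip
{\it Step 2. Time derivatives.} Let $w=\pa_t^{k-1}\tu$. The pair $(v,j)=\pa_t^k(\tu,\tJ)$ solves \eqref{lin}, and the bound in \eqref{back} follows from the bound on $\cN_{k-1}$. The source $F$ contains at most $k-1$ time derivatives of $\tJ$ and $\tB$. The source $G$ contains at most $k-1$ time derivatives of $\tu$ and $k$ of $\tB$. So $|F|_0$ and $|G|_0$ are negligible, and $|\pa_tF|_0\le C(\cN_k+\cR_k)$. Since $F(0)=0$, for any subinterval $I$,
$$\Big|\int_I(F,\pa_tw)\Big|\le2\big(2|F|_0|\pa_tF|_0\big)^{1/2}\sup\|w\|+|\pa_tF|_0|w|_0 .$$
The square root of the right-hand side is negligible.

We apply Proposition \ref{linear} successively on intervals $[t_i,t_{i+1}]$ of length at most $\tau$. On each of them $P(w-\zeta)=D^2w$, so that $\sup\|w-\zeta\|\le\|w(t_i)\|+|w|_1$. The last norm is negligible by Step 1. By induction on $i$, the quantities $|j|_0$, $\sqrt\nu|v|_0$, $\sup\|b\|_*$ and $\sup\|w\|$ are negligible.

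\smallskip
{\it Step 3. Space derivatives.} We argue by descending induction on $l<k$. Let $\Gamma=D^{2(k-l)}\pa_t^l$ and $(v,j)=\Gamma(\tu,\tJ)$. Then
$$(\nu+\lambda^{-1}\cC)v+\cC_Bj=F_l,\qquad j+\cC_Bv=G_l ,$$
where
\begin{align*}
F_l&=\Gamma\big(\PP(J^a\times\tB)+R_1\big)-[\Gamma,\cC_B]\tJ,\\
G_l&=\Gamma\big(\PP(u^a\times\tB)+R_2-K\pa_t\tJ\big)-[\Gamma,\cC_B]\tu .
\end{align*}
We have $|F_l|_1\le C(\cN_k+\cR_k)$. The norms $|v|_{-1}$ and $|G_l|_0$ are negligible, by Step 1 and because $|\Gamma K\pa_t\tJ|_0\le C|\pa_t^{l+1}\tJ|_{2(k-l-1)}$. By skew-symmetry,
$$|j|_0^2+\nu|v|_0^2\le|F_l|_1|v|_{-1}+|G_l|_0|j|_0 .$$
So $|j|_0$ and $\sqrt\nu|v|_0$ are negligible. This covers all the terms of $\cN_k$.
\end{proof}

\subsection{Construction of solutions}

\begin{Prop}\label{exist}
Assume that $B^a([0,T])\subset\cK$. If $\cR_{10}$ is small enough, then \eqref{damped} with $\nu=0$ has a smooth solution on $[0,T]$, vanishing to infinite order at $t=0$, such that $B(t)$ is admissible and $\cN_k(T)\le C_k\cR_k$ for all $k\ge10$. The threshold depends only on $\cK$ and on upper bounds for $T$ and for the derivatives of $u^a,J^a,V$. The constant $C_k$ depends also on a bound for $\cR_{k-1}$.
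\end{Prop}

\begin{proof}
{\it Step 1. Local solutions for $\nu>0$.} Fix $k\ge10$. The operator $(\nu+\lambda^{-1}\cC)^{-1}$ is bounded on every $\cH^m\cap\LL$. Eliminating $\tu$, we get
$$K\pa_t\tJ+\cM_B\tJ=\mathcal F(\tB),\qquad\cM_B:=1-\cC_B(\nu+\lambda^{-1}\cC)^{-1}\cC_B ,$$
where $\mathcal F$ is a continuous polynomial map on $Y^k$. Note that $(\cM_Bj,j)\ge\|j\|^2$. We claim that a solution in $Y^k(t_0)$, with $0\le t_0<T$, extends uniquely to a longer interval.

Let $\cM:=\cM_{B(t_0)}$. As $B(t_0)\in\cH^{2k}$, the commutator $[D^{2m},\cM]$ maps $\cH^{2m-1}$ to $L^2$ for $m\le k$. So $\|j\|_{2m}\le C\|\cM j\|_{2m}$, and $\cM$ is invertible on $\cH^{2m}\cap\LL$ by the method of continuity. Let $Z^k$ be the space of those $y\in Y^k$ for which $\pa_t^k\sB y$ is continuous in $L^2(\R^3)$, with the natural norm. Then $K\pa_t+\cM$ has a bounded causal inverse from $Y^k$ to $Z^k$. Indeed, the Laplace transform and the energy identity give the time derivatives, and the invertibility of $\cM$ then gives the space derivatives.

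Write the equation as $(K\pa_t+\cM)\tJ=\Phi(\tJ)$, with $\Phi(\tJ)=(\cM-\cM_B)\tJ+\mathcal F(\tB)$. Extend $\Phi(\tJ)$ from $(0,t_0)$ to some $\hat\Phi\in Y^k(T)$, and let $\hat J=(K\pa_t+\cM)^{-1}\hat\Phi$. We look for $\hat J+y$, with $y$ in the unit ball of $Z^k(t_0+\delta)$ and $y=0$ before $t_0$. As $\delta\to0$, the norm of $\Phi(\hat J)-\hat\Phi$ in $Y^k(t_0+\delta)$ tends to zero. So does the Lipschitz constant of $y\mapsto\Phi(\hat J+y)$. Indeed, the derivatives of weight $2k$ of $y$ come with a factor $B-B(t_0)$, which is uniformly small on $[t_0,t_0+\delta]$. The norms of $y$ up to weight $2k-1$, and of $\sB y$ up to weight $2k$, are at most $C\sqrt\delta\,\|y\|_{Z^k}$. The contraction principle proves the claim.

\smallskip
{\it Step 2. Uniform bounds.} Admissibility is open. So, for some small $\eta>0$, the bound $\cN_9\le\eta$ keeps $B(t)$ in a fixed $C^3$-compact set of admissible fields. As long as it holds, Proposition \ref{high} and \eqref{poincare} give $\cN_{10}\le C\cR_{10}$ and $\cN_9\le C'\cR_{10}\le\eta/2$, for $\cR_{10}$ and $\nu$ small. By continuity and Step 1, the solution exists on $[0,T]$.

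By induction on $k$ and the same argument, it belongs to $Y^k(T)$ and satisfies $\cN_k(T)\le C_k\cR_k$, for $\nu$ small depending on $k$. We let $\nu\to0$ and extract a diagonal subsequence.
\end{proof}

\subsection{Conclusion}
We now prove Theorem \ref{main}, with $\lambda=1$.

(a) By Borel's lemma, there is a smooth $(u^a,J^a)$ with values in $\LL_0\times\LL$ whose Taylor series at $t=0$ is the given formal solution. We define $R_2$ by \eqref{R2}. Then $R_1,R_2$ vanish to infinite order at $t=0$. On a short interval, $B^a(t)$ is admissible, and $\cR_{10}\to0$ as $T\to0$. Proposition \ref{exist} applies.

(b) The difference $(v,j)=(u'-u,J'-J)$ solves \eqref{lin} with $\nu=0$, $F=\PP(j\times b)$ and $G=\PP(u'\times b)$. As $u'$, $v$ and $j$ are bounded,
$$\|F\|+\|G\|\le C\|b\|,\qquad|(F,v)|\le C\|j\|\|b\| .$$
Proposition \ref{linear} and Gronwall's lemma, applied on successive intervals, give the estimate. If $b(0)=0$, they also give $\zeta=0$, so that $v=0$.

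(c) Let $T$ be the time in question. We take $(u^a,J^a)=\chi(t)(u,J)$, with $\chi=1$ near $0$ and $\chi=0$ near $T$, and define $R_2$ by \eqref{R2}. Then $\cN_9$ is bounded up to $T$. By Proposition \ref{high} with $\nu=0$, so is every $\cN_k$. Hence the solution is smooth up to $T$, and $B(T)$ is admissible and compatible. Part (a) continues it with the same Taylor series at $T$. \qed

\section{Stable and unstable Taylor states}\label{sec5}

\subsection{Examples}
As in \cite{LIJ}, we obtain Taylor states by symmetry. Let $\mathsf R=\operatorname{diag}(1,-1,-1)$, and call $B$ {\it symmetric} if $B(\mathsf Rx)=\mathsf RB(x)$. Then $\curl B\times B$ is symmetric too, while every $\zeta\in\cG$ satisfies $\zeta(\mathsf Rx)=-\mathsf R\zeta(x)$. So any symmetric insulated field is a Taylor state.

\smallskip
{\it Admissible states.} Let $j_1$ be the spherical Bessel function of order one, $k>\pi$ its first positive zero, and
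$$B^p:=\curl\Big(\frac{j_1(\pi|x|)}{|x|}\,e_1\times x\Big),\qquad B^t:=\frac{j_1(k|x|)}{|x|}\,e_1\times x .$$
These are classical free decay modes. They are smooth, insulated and symmetric, and
\begin{equation}\label{Bstar}
B^*(t):=e^{-\pi^2t}B^p+Ae^{-k^2t}B^t,\qquad A>0,
\end{equation}
solves $\pa_tB^*=\Delta B^*$. On the axis, $B_1^*$ is even and $B^*_2$ is odd, and neither vanishes identically near $z=0$. This gives (H1). On $\{z=0\}$ we have $B^*_s=2e^{-\pi^2t}s^{-1}j_1(\pi s)\cos\phi$, which gives (H2).

Next, $B^p_s$ is proportional to $\cos\phi$, and $B^t_s=-z|x|^{-1}j_1(k|x|)\sin\phi$. So their contributions to $\langle(B_s^*)^2\rangle$ add up. The first is bounded below near $s=1$, and the second is bounded below away from $s=1$. Since $g$ does not depend on $A$, condition \eqref{crit} holds on any given interval $[0,T]$ for $A$ large.

The same verification applies if we add any smooth axisymmetric insulated field to a nonzero multiple of $B^*(t)$. In particular, all such axisymmetric fields are limits of admissible fields.

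\smallskip
{\it Unstable states.} Let $Y=x_2z$, let $\ell>0$ be small, and set
$$B^\sharp:=\curl\big(\alpha_1(|x|)\,x\times\na Y\big)+\alpha_2(|x|)\,e_1\times x .$$
We choose smooth profiles with $\alpha_1=-\frac16$ and $\alpha_2=\frac12$ on $[0,1-\ell]$, with
$$\alpha_1(1)=-\tfrac16,\qquad\alpha_1'(1)=\tfrac56,\qquad\alpha_2(1)=0 ,$$
and with $\alpha_1,\alpha_1',\alpha_2$ bounded uniformly in $\ell$. Then $B^\sharp$ is symmetric and uniformly bounded. It is insulated, with exterior field $-\frac13\na(|x|^{-5}Y)$. Moreover $x\cdot B^\sharp=Y$ on $\Sp^2$, $B^\sharp=x_2e$ for $|x|\le1-\ell$, and $B^\sharp_s=0$ on $\{z=0\}$.

Take $\omega=s^2$. The first integral in \eqref{Q} is $O(\ell)$. We have $g=x_1z$ and $Ng=g/3$. The function $\omega g$ is even and has zero mean, so its spherical components $(\omega g)_l$ have degrees $l=2,4,\dots$ The second integral in \eqref{Q} thus equals
$$\sum_{l\ge4}\Big(\frac1{l+1}-\frac13\Big)\|(\omega g)_l\|_{L^2(\Sp^2)}^2<0 .$$
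So $Q_{B^\sharp}(\zeta)<0$ for small $\ell$. The same holds for the Taylor state $B_0=B^\sharp+\eta B^*(0)$ with $\eta>0$ small. This state satisfies (H1)--(H2), since $B^\sharp$ does not affect the verification made above. This proves the first assertion of Theorem \ref{unstable}.

\subsection{Proof of Theorem \ref{weak}}
Let $J^*=\curl B^*$. By Lemma \ref{range}, $\PP(J^*\times B^*)=\cC U^*$ for some smooth $U^*(t)\in\LL_0$. We take $J^a=J^*$ and $u^a=V+\lambda U^*$, so that $R_1=0$. We set $R_2=-\lambda\chi(t)\,\cC_{B^*}U^*$, where $\chi$ is smooth, vanishes near $0$ and equals one on $[t_0,T]$. Then \eqref{R2} holds on $[t_0,T]$, and $\cR_k=O(\lambda)$ for all $k$. Proposition \ref{exist} gives the solution. For $f=0$, we may take $V=0$ and \eqref{Bstar}. \qed

\subsection{Proof of Theorem \ref{unstable}}
Let $B_0=\sB J_0$ be as in the theorem. By Lemma \ref{lemQ}, $Q_{B_0}$ is a closed semibounded form on $\cG\cap H^1$, which embeds compactly in $\cG$. Since it takes negative values, it has an eigenfunction $\xi$ with eigenvalue $-\gamma^2<0$. Let $U$ be given by Lemma \ref{range}, with $\cC U=\PP(J_0\times B_0+f(0))$. We set $\delta=\sqrt\eps$ and
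$$v(\tau):=u^\eps(\delta\tau),\qquad b(\tau)=\sB j(\tau):=\frac{B^\eps(\delta\tau)-B_0}\delta,\qquad f_1(\tau):=\frac{f(\delta\tau)-f(0)}\delta .$$
Let $\Sigma v$ be the symmetric gradient of $v$. For smooth $w\in\LL$, the weak form of \eqref{MHD} and \eqref{ab} give
\begin{multline}\label{w1}
\frac d{d\tau}(v,w)+\frac1\delta(\cC(v-U),w)=-(b,b[w])_*+(J_0\times b+f_1,w)\\
+\delta(v\cdot\na w,v)+\delta(j\times b,w)-\frac{2E}\delta(\Sigma v,\Sigma w),
\end{multline}
and
\begin{equation}\label{w2}
\pa_\tau Kj=-J_0-\delta j+\PP\big(v\times(B_0+\delta b)\big).
\end{equation}
Extending $w$ and $J_0$ smoothly to $\R^3$ and integrating by parts, we see that $|(j\times b,w)|\le C\|b\|_*^2$ and $|(j,J_0)|\le C\|b\|_*$.

We combine the energy inequality with \eqref{w2} tested against $J_0$:
\begin{multline*}
\frac12\big(\|v\|^2+\|b\|_*^2\big)+\int_0^\tau\Big(\delta\|j\|^2+\frac{2E}\delta\|\Sigma v\|^2\Big)\\
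\le\frac12\|u_0\|^2+\int_0^\tau\Big((J_0\times b+f_1,v)-(j,J_0)+\frac1\delta(\cC U,v)\Big).
\end{multline*}
The only singular term is the last one. By \eqref{w1} with $w=U$, it equals $\frac d{d\tau}(v,U)$ up to an error of at most $\frac E\delta\|\Sigma v\|^2+C(1+\|v\|^2+\|b\|_*^2)$. By Gronwall's lemma, on bounded intervals of $\tau$, the fields $v$ and $b$ are bounded in $L^\infty L^2$, while $\sqrt\delta\,j$ and $\sqrt{E/\delta}\,\Sigma v$ are bounded in $L^2L^2$.

Consider a weak limit point, still denoted by $(v,b)$. Multiplying \eqref{w1} by $\delta$ shows that $v-U\in\cG$. Let $\zeta:=\int_0^\tau(v-U)$. By \eqref{w2} and Lemma \ref{lemQ}, $\zeta\in L^\infty_{loc}H^1$ and
$$b=b[\zeta]+\tau b_1,\qquad b_1:=b[U]-\sfb(J_0).$$
For smooth $w\in\cG$, the Coriolis term and $f_1$ drop out of \eqref{w1}, and the second line tends to zero in $L^2_{loc}$. So $(v(\tau),w)$ converges locally uniformly in $\tau$, and by density this holds for all $w\in\cG$. By \eqref{Q2}, the limit satisfies
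$$\frac{d^2}{d\tau^2}(\zeta,w)+Q_{B_0}(\zeta,w)=\tau L(w),\qquad L(w):=(J_0\times b_1,w)-(b_1,b[w])_* .$$
This identity extends to $w\in\cG\cap H^1$. So $y:=(\zeta,\xi)$ solves
$$y''=\gamma^2y+\tau L(\xi),\qquad y(0)=0,\qquad y'(0)=(u_0-U,\xi).$$
With $c_0:=(U,\xi)-L(\xi)/\gamma^2$, we find
$$(v(\tau),\xi)=(U,\xi)+y'(\tau)=c_0+\big((u_0,\xi)-c_0\big)\cosh\gamma\tau .$$
The limit does not depend on the subsequence, and $\tau$ is arbitrary. The theorem follows. \qed

\end{document}
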